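\documentclass{llncs}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{\mathsf R}
\newcommand{\defect}{\mathrm{def}}
\newcommand{\lt}[1]{\mathsf{#1}}
\newcommand{\EXPSPACE}{\textsc{Expspace}}

\title{On the Complexity of Disambiguating\\ Weighted Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We give a disambiguation algorithm for tropical weighted automata with
integer weights that succeeds whenever an equivalent unambiguous
automaton exists. For an input with $n$ states and weights of absolute
value at most $W$, its output has $(2W)^{2^{O(n\log n)}}$ states, and we
show that $W^{2^{\Omega(n)}}$ states can be necessary. We prove that
deciding whether an equivalent unambiguous automaton exists is
\EXPSPACE-complete, and that the same holds for an equivalent
deterministic automaton. The best upper bound previously known for these
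two problems was primitive recursive. The termination problems for
weighted determinization and for the pre-disambiguation algorithm of
Mohri and Riley are also shown to be \EXPSPACE-complete.
\end{abstract}

\section{Introduction}

Weighted finite automata (WFAs) over the tropical semiring represent sets
of scored hypotheses in speech and language processing, and quantitative
properties in verification. They are much easier to use when each string
has at most one accepting path: the best strings, for example, are then
found by searching for the best paths. Not every WFA has such an
\emph{unambiguous} equivalent. It is therefore natural to ask which ones
do, how to compute it, and at what cost.

Mohri and Riley \cite{MR} gave a disambiguation algorithm whose first
stage, \emph{pre-disambiguation}, need not terminate. They proved that it
terminates under the weak twins property, and also whenever weighted
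determinization \cite{Mohri} does. They asked for a characterization of
the WFAs that have an unambiguous equivalent, for a characterization of
those to which their algorithm applies, and for an algorithm with a
larger domain. Another general disambiguation framework was recently
proposed in \cite{CMR}.

The existence of an unambiguous or deterministic equivalent was known to
be decidable for finitely ambiguous \cite{KLMP} and polynomially
ambiguous \cite{KL} inputs. Almagor, Arbel and Sheinvald settled the
general case. They proved that the existence of a deterministic
equivalent is decidable \cite{AAS1}, reduced the unambiguous case to it
\cite{AAS2}, and obtained a primitive recursive upper bound \cite{AAS3}.
To our knowledge, no elementary upper bound and no lower bound beyond
\textsc{Pspace}-hardness were known. Over a one-letter alphabet, the
deterministic case is coNP-complete \cite{Unary}.

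This paper determines the complexity of these problems. We give an
algorithm that disambiguates every integer-weighted WFA that has an
unambiguous equivalent, and that detects when there is none. It works in
exponential space and its output has doubly exponential size. We prove
that both costs are unavoidable. The same results hold for deterministic
equivalents, and we also obtain the exact complexity of deciding whether
the algorithms of \cite{MR} and \cite{Mohri} terminate.

Our proofs do not use the results of \cite{AAS1,AAS2,AAS3}, but they draw
on several earlier ideas. Pruned subset constructions, and
characterizations by bounded gaps between paths, appear in
\cite{FJLPR,AAS1,AAS2}. Our contexts are the classical bimachine
annotation and play the part of the commitments of \cite{AAS2}. The level
function of Section~\ref{sec:defect} is a variant of the potential of
\cite{AAS1,AAS3}, and our induction on the number of paths far from that
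level is related to their zooming technique and to Rackoff's argument
\cite{Rackoff}. Sending large matrix entries to infinity goes back to the
theory of limitedness \cite{Hashiguchi,Simon}. We do it with
Boja\'nczyk's game \cite{Bojanczyk}, which replaces the cactus letters of
\cite{AAS1,AAS3} and costs only a polynomial at each step of the
induction. The lower bound follows Lipton's scheme of repeated squaring
\cite{Lipton}.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:pruned}
describes a pruned form of pre-disambiguation and shows that the required
pruning threshold is controlled by one quantity, the \emph{defect}.
Section~\ref{sec:defect} proves our main technical result: a finite
defect is at most doubly exponential. Section~\ref{sec:algo} derives the
algorithms and Section~\ref{sec:lower} the lower bounds. The remaining
proofs are in the appendix.

\section{Preliminaries}
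\label{sec:prelim}

A WFA $A=(\Sigma,Q,I,F,E,\lambda,\rho)$ has alphabet $\Sigma$, states
$Q$, initial states $I$, final states $F$, weighted transitions $E$, and
initial and final weights $\lambda$ and $\rho$. The value $A(x)$ is the
least total weight of an accepting path labeled with $x$, or $\infty$ if
there is none. An accepting path attaining this value is \emph{optimal}.
Input automata are trim and have $n\ge1$ states. Their weights are
integers, written in binary, of absolute value at most $W\geq1$. Rational
weights reduce to this case by scaling.

We call $A$ \emph{disambiguable} if it is equivalent to an unambiguous
WFA, and \emph{sequentializable} if it is equivalent to a deterministic
one. The equivalent automaton is allowed to have real weights.

We write $\delta(P,x)$ for the set of states reached from $P$ by reading
$x$, and $\delta^{-1}(S,x)$ for the set of states from which reading $x$
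can lead to $S$. The least weight of a path labeled with $x$ from $I$ to
$q$, initial weight included, is $\alpha(x,q)$. The transition matrix of
a letter $a$ is $M_a$, and products of matrices and vectors are min-plus
products. For a matrix $M$ we put $M(R,C)=\min_{p\in R,q\in C}M(p,q)$,
with $\min\emptyset=\infty$.

Following \cite{MR}, $p\,\R^*q$ means that some string is accepted from
both $p$ and $q$. A relation $\R\supseteq\R^*$ is \emph{admissible} if
$p'\,\R\,q'$, $p'\in\delta(p,x)$ and $q'\in\delta(q,x)$ imply
$p\,\R\,q$. Both $\R^*$ and the complete relation $\R_0$ are admissible.
For each $x$ and $q\in\delta(I,x)$, $\R$-pre-disambiguation creates a
state that records $q$ and, up to a common additive constant, the values
$\alpha(x,p)$ with $p\,\R\,q$. With integer weights, it therefore
terminates if and only if
\[
\Delta_\R=\sup\{|\alpha(x,p)-\alpha(x,q)| : x\in\Sigma^*,\
p,q\in\delta(I,x),\ p\,\R\,q\}
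\]
is finite. Likewise, weighted determinization \cite{Mohri} terminates if
and only if $\Delta_{\R_0}$ is finite.

\section{Pruned pre-disambiguation}
\label{sec:pruned}

\subsection{Contexts and the defect}

A \emph{context} is a pair $\tau=(P,S)$ such that $P=\delta(I,x)$ and
$S=\delta^{-1}(F,y)$ for some strings $x,y$, and such that
$X_\tau=P\cap S$ is not empty. It is \emph{initial} if $P=I$ and
\emph{final} if $S=F$. There are at most $4^n$ contexts. We draw an edge
$e$ labeled with $a$ from $\tau=(P,S)$ to $\tau'=(P',S')$ when
$P'=\delta(P,a)$ and $S=\delta^{-1}(S',a)$. Paths in this graph are
called \emph{walks}.

A string is accepted if and only if it labels a walk from an initial to a
final context. That walk is unique, since its first components are
determined from the left and its second components from the right. Every
walk is a factor of the walk of an accepted string.

Let $M_e$ be the restriction of $M_a$ to $X_\tau\times X_{\tau'}$. By
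construction, \emph{every row and every column of $M_e$ has a finite
entry}. For a walk $z=e_1\cdots e_T$ through $\tau_0,\dots,\tau_T$, put
$M_z=M_{e_1}\cdots M_{e_T}$. A \emph{path over $z$} is a path of $A$ with
the same label whose state at each position $t$ lies in $X_{\tau_t}$. The
accepting paths of a string are exactly the paths over its walk. Let
$\phi(z)$ be the least weight of a path over $z$, that is, the least
entry of $M_z$.

\begin{definition}
The \emph{defect} of $A$ is
$\defect(A)=\sup\,\bigl(\phi(zz')-\phi(z)-\phi(z')\bigr)$, where $z$ and
$z'$ range over consecutive walks.
\end{definition}

\subsection{Construction}

Fix an integer $\theta\ge0$. For a vector $v$ with a finite entry, let
$[v]$ be obtained by subtracting $\min v$ from all entries and then
replacing those above $\theta$ by $\infty$. The WFA $U_\theta$ has states
$(\tau,s)$, where $s\in\{0,\dots,\theta,\infty\}^{X_\tau}$ and
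$\min s=0$.
\begin{itemize}
\item For each initial context $\tau$, with $v=\lambda|_{X_\tau}$, the
state $(\tau,[v])$ is initial with weight $\min v$.
\item For each edge $e$ from $\tau$ to $\tau'$, there is a transition
from $(\tau,s)$ to $(\tau',[sM_e])$ with the label of $e$ and with weight
$\min(sM_e)$.
\item If $\tau$ is final, then $(\tau,s)$ is final with weight
$\min_q(s(q)+\rho(q))$.
\end{itemize}
Since no row of $M_e$ is entirely infinite, all these weights lie in
$[-W,W]$. There are at most $4^n(\theta+2)^n$ states.

\subsection{Properties of the construction}

\begin{proposition}
\label{prop:pruned}
$U_\theta$ is unambiguous, accepts the same strings as $A$, and satisfies
$U_\theta\ge A$. It is equivalent to $A$ if $\theta\ge\defect(A)+4W$, or
if $\theta\ge\Delta_\R$ for some admissible $\R$.
\end{proposition}

\begin{proof}
The accepting paths of $U_\theta$ correspond bijectively to the walks
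from an initial to a final context, which gives the first two claims. Fix
such a walk, with label $x$. Let $(\tau_t,s_t)$ be the state of
$U_\theta$ at position $t$, and $m_t$ the weight accumulated so far. By
induction, each finite value $m_t+s_t(q)$ is the weight of a path of $A$
from $I$ to $q$ over the first $t$ edges, initial weight included. Hence
$U_\theta(x)\ge A(x)$.

Let $\pi$ be an optimal path for $x$, with state $q_t$ and accumulated
weight $\pi_t$ at position $t$. Suppose that
\begin{equation}
\label{eq:survive}
\pi_t\le m_t+\theta\quad\text{for all }t.
\end{equation}
Then, by induction, the entry of $q_t$ is never pruned and
$m_t+s_t(q_t)\le\pi_t$. Thus $U_\theta(x)=A(x)$.

To verify \eqref{eq:survive}, split the walk at position $t$ as $zz'$. We
have
\[
\pi_t+\phi(z')-W\le A(x)\le\phi(zz')+2W
\le\phi(z)+\phi(z')+\defect(A)+2W
\]
and $m_t\ge\phi(z)-W$, so $\pi_t\le m_t+\defect(A)+4W$. Next, let $y$ be
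the label of $z$ and choose $p$ with $s_t(p)=0$. Then
$m_t\ge\alpha(y,p)$, $\pi_t=\alpha(y,q_t)$ and $p\,\R^*q_t$, so
$\pi_t\le m_t+\Delta_\R$. \qed
\end{proof}

\begin{proposition}
\label{prop:necessary}
$A$ is disambiguable if and only if its defect is finite.
\end{proposition}

\begin{proof}
One direction is Proposition~\ref{prop:pruned}. For the other, let $U$ be
an unambiguous WFA equivalent to $A$. Consider an accepted string $xyx'$.
Let $z$ be the part of its walk that reads $y$, and let $\pi$ be the part
of its accepting path in $U$ that reads $y$. Replace $x$ by a shortest
string that gives the same set $\delta(I,x)$ and leads in $U$ from an
initial state to the origin of $\pi$. Replace $x'$ in the symmetric way.
The lengths of the new strings are bounded in terms of $A$ and $U$ alone.

For the new string $xyx'$, the value of $A$ is within a constant of
$\phi(z)$. By unambiguity, the value of $U$ is within a constant of the
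weight $w[\pi]$. Hence $|\phi(z)-w[\pi]|\le b$, where $b$ depends only on
$A$ and $U$. Now embed any walk $zz'$ in the walk of an accepted string,
and apply this inequality to $z$, $z'$ and $zz'$. Since path weights are
additive, $\defect(A)\le3b$. \qed
\end{proof}

\section{A bound on the defect}
\label{sec:defect}

Proposition~\ref{prop:necessary}, like the gap characterization of
\cite{AAS2}, does not say how large a threshold is needed. The next
theorem does.

\begin{theorem}
\label{th:defect}
There is an absolute integer constant $c$ such that, if $\defect(A)$ is
finite, then $\defect(A)\le2\,(2W)^{(cn^3)^n}$.
\end{theorem}

We will measure the weights along a walk against a moving reference
level. If a path falls very far relative to that level, we will cut out a
cycle of pieces of the walk in which it still falls. Pumping this cycle
will contradict the finiteness of the defect.

\subsection{Entry sets, exit sets and the level}

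A set $C\subseteq X_\tau$ is an \emph{exit set} of $\tau$ if
$M_z(X_\sigma,C)-\phi(z)$ is bounded as $z$ ranges over all walks from
any context $\sigma$ to $\tau$. In other words, $C$ always contains the
end of a nearly cheapest path. The set $X_\tau$ is an exit set, the empty
set is not, and supersets of exit sets are exit sets. A set
$R\subseteq X_\tau$ is an \emph{entry set} if $X_\tau\setminus R$ is not
an exit set. The \emph{level} of a vector $v\in\mathbb Z^{X_\tau}$ is
\[
\Psi(v)=\max_{C\text{ exit set of }\tau}\ \min_{q\in C}v(q).
\]
It is one of the entries of $v$. Directly from the definitions,
\begin{equation}
\label{eq:level}
\begin{aligned}
&\{q:v(q)\ge\Psi(v)\}\text{ is an exit set, and}\\
&\{q:v(q)\le\Psi(v)\}\text{ is an entry set.}
\end{aligned}
\end{equation}
Supersets of entry sets are entry sets. These notions are used only in
the analysis and are never computed.

\begin{lemma}
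\label{lem:level}
\begin{enumerate}
\item[(i)] For every edge $e$ from $\tau$ to $\tau'$ and every
$v\in\mathbb Z^{X_\tau}$, we have $\Psi(vM_e)\le\Psi(v)+W$.
\item[(ii)] Let $\defect(A)$ be finite, let $R$ be an entry set of
$\tau$, and let $C$ be an exit set of $\tau'$. Then $M_z(R,C)-\phi(z)$ is
bounded over the walks $z$ from $\tau$ to $\tau'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $C'$ be an exit set of $\tau'$, with bound $b$, and let $C$ be
the set of its predecessors under $e$. For any walk $z$ from $\sigma$ to
$\tau$,
\[
M_z(X_\sigma,C)\le M_{ze}(X_\sigma,C')+W\le\phi(ze)+b+W\le\phi(z)+b+2W.
\]
The last step holds because every row of $M_e$ has a finite entry. So $C$
is an exit set, and $\min_{C'}vM_e\le\min_Cv+W\le\Psi(v)+W$.

(ii) Let $b$ be the bound for $C$ and put $D=\defect(A)+b$. Since $R$ is
an entry set, there is a walk $y$ ending in $\tau$ over which every path
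of weight at most $\phi(y)+D$ ends in $R$. Some path over $yz$ ends in
$C$ and has weight at most $\phi(y)+\phi(z)+D$. Its two parts weigh at
least $\phi(y)$ and $\phi(z)$, hence at most $\phi(y)+D$ and $\phi(z)+D$.
The second part therefore leads from $R$ to $C$ with weight at most
$\phi(z)+D$. \qed
\end{proof}

\subsection{Pumping large entries}

A \emph{shifted walk} is a walk $z=e_1\cdots e_T$ together with integers
$\beta_1,\dots,\beta_T$. The \emph{shifted weight} of a transition over
$e_t$ is its weight minus $\beta_t$. The \emph{matrix} of the shifted
walk is $M_z-\sum_t\beta_t$. A \emph{segment} is a path over a factor of
$z$, possibly an empty one.

The following lemma says that, if no segment is very negative, the large
entries of the matrix can be made arbitrarily large while the small ones
are kept exactly. It is proved in Appendix~\ref{app:pump}.

\begin{lemma}
\label{lem:pump}
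There is an absolute constant $c_1\geq1$ with the following property. Let
$\theta\ge\max(n,2W)$ be an integer. Consider a shifted walk from $\tau$
to $\tau'$ in which every segment has shifted weight at least $-\theta$,
and whose matrix $N$ has an entry smaller than $\theta$. Then, for every
$H$, there is a shifted walk from $\tau$ to $\tau'$ whose matrix $N'$
satisfies, for all $p$ and $q$:
\begin{enumerate}
\item[(i)] $\min(N'(p,q),\theta)=\min(N(p,q),\theta)$;
\item[(ii)] if $N(p,q)>\theta^{c_1n^2}$, then $N'(p,q)\ge H$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{th:defect}}

For $K\ge2$, put $J(K)=n\,16^n(6K+1)^n$ and $\theta(K)=2KJ(K)$. Since
$\theta(K)\le K^{O(n)}$, we can choose $c$ so that
$K^{cn^3}\ge4\,\theta(K)^{c_1n^2}$ for all $n\ge1$ and $K\ge2$. Define
\[
\Lambda_n=2W,\qquad\Lambda_k=\Lambda_{k+1}^{cn^3}\quad(0\le k<n).
\]

Fix a walk $z=e_1\cdots e_T$ through $\tau_0,\dots,\tau_T$. Let $v_0$ be
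the zero vector on $X_{\tau_0}$, and let $v_t=v_{t-1}M_{e_t}$ and
$\Psi_t=\Psi(v_t)$. All entries of $v_t$ are finite. Shift the walk by
$\beta_t=\Psi_t-\Psi_{t-1}$. From now on, the weights of segments are
shifted weights. By Lemma~\ref{lem:level}(i), each transition weighs at
least $-2W$.

The \emph{height} of $q$ at position $t$ is $h_t(q)=v_t(q)-\Psi_t$. At
every position, some state has height $0$. A segment of weight $w$ from
$p$ at position $t$ to $q$ at position $t'$ satisfies
\begin{equation}
\label{eq:height}
h_{t'}(q)\le h_t(p)+w.
\end{equation}

We will show that every segment weighs more than $-\Lambda_0$. This is
enough, because for any factorization $z=z_1z_2$ at a position $t$ it
gives
\[
\phi(z_1)+\phi(z_2)\ge(\Psi_t-\Psi_0-\Lambda_0)+(\Psi_T-\Psi_t-\Lambda_0)
=\Psi_T-2\Lambda_0\ge\phi(z)-2\Lambda_0 .
\]

\paragraph{Step 1: choosing the scale.}
Call a segment \emph{$\Lambda$-far} if, at each of its positions, its
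height has absolute value at least $\Lambda$. Call segments
\emph{disjoint} if no two are in the same state at the same position.
Consider the following statement.
\begin{quote}
$(P_k)$ Over some interval of positions, there is a segment of weight at
most $-\Lambda_k$, and there are $k$ disjoint $\Lambda_k$-far segments.
\end{quote}
Here all the segments span the interval, and the first one may meet the
others. Suppose, for a contradiction, that $(P_0)$ holds. The statement
$(P_n)$ fails, since some state always has height $0$. So there is a
$k<n$ such that $(P_k)$ holds and $(P_{k+1})$ fails. Put
\[
L=\Lambda_k,\qquad K=\Lambda_{k+1},\qquad J=J(K),\qquad\theta=2KJ.
\]
Then $K\ge2W$, $\theta\ge\max(n,6K)$ and
$L\ge4\theta^{c_1n^2}\geq\max(12K,2KJ)$. Fix an interval that witnesses
$(P_k)$, and let $\chi$ be its segment of weight at most $-L$.

Cut this interval from left to right into \emph{blocks}, ending each
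block as soon as it contains a segment of weight at most $-K$. A
remainder may be left, in which all segments weigh more than $-K$. Two
facts hold in each block.
\begin{enumerate}
\item[(B1)] Every segment inside the block weighs more than
$-K-2W\ge-2K$.
\item[(B2)] Every segment spanning the block has, at some position, a
height $h^*$ with $|h^*|<K$ or $|h^*|\ge L$.
\end{enumerate}
Indeed, a segment violating (B2) would be $K$-far and disjoint from the
$k$ given $L$-far segments. Restricting these $k+1$ segments to the
interval of the block's segment of weight at most $-K$ would establish
$(P_{k+1})$.

\paragraph{Step 2: summarizing a block.}
To each block boundary $t$, attach
\begin{gather*}
R=\{q:h_t(q)<L/2\},\qquad C=\{q:h_t(q)>-L/2\},\\
u(q)=\max\bigl(-3K,\min(3K,h_t(q))\bigr).
\end{gather*}
By \eqref{eq:level}, $R$ is an entry set and $C$ is an exit set. Consider
a block with matrix $N$, with data $R,C,u$ and heights $h$ at its start,
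and with data $R',C',u'$ and heights $h'$ at its end. We claim that
whenever $N(p,q)\le L/4$:
\begin{enumerate}
\item[(a)] if $p\in R$, then $q\in R'$;
\item[(b)] if $q\in C'$, then $p\in C$;
\item[(c)] if $p\in R$ and $q\in C'$, then $N(p,q)\ge u'(q)-u(p)$.
\end{enumerate}
Take a segment of weight $N(p,q)$ from $p$ to $q$, and split it at a
position given by (B2). By (B1), the weights $w_1,w_2$ of its two parts
lie strictly between $-2K$ and $L/4+2K$. By \eqref{eq:height},
$h^*\le h(p)+w_1$ and $h'(q)\le h^*+w_2$.

If $p\in R$, then $h^*<3L/4+2K\le L$, so $h^*<K$ by (B2). Hence
$h'(q)<L/4+3K\le L/2$, which proves (a).

If $q\in C'$, then $h^*>-3L/4-2K\ge-L$, so $h^*>-K$ by (B2). Hence
$h(p)>-L/4-3K\ge-L/2$, which proves (b).

In case (c) we thus have $|h^*|<K$. First, $u(p)+w_1\ge h^*$. This holds
because either $u(p)\ge h(p)$, or $u(p)=3K$ and then $u(p)+w_1>K$.
Second, $h^*+w_2\ge u'(q)$. This holds because either $u'(q)\le h'(q)$,
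or $u'(q)=-3K<h^*+w_2$. Adding the two inequalities proves (c).

\paragraph{Step 3: extracting a cycle.}
Label each boundary with its context, its data $R,C,u$, and the state of
$\chi$. There are at most $J$ labels. View each block as an arc between
the labels of its two boundaries, and give this arc the weight of $\chi$
on the block. Each arc weighs more than $-2K$. The arcs form a path in
this graph, of total weight less than $-L+K<-2K(J-1)$.

Decompose that path into simple cycles and a simple path. The simple path
has fewer than $J$ arcs, so one of the cycles has weight at most $-1$.
Let $N_1,\dots,N_\ell$, with $\ell\le J$, be the matrices of its blocks,
and let $\tau,R,C,u$ belong to its first label. Since the cycle is
negative, each of its arcs weighs less than $2KJ=\theta$.

\paragraph{Step 4: pumping.}
Fix an integer $\nu\ge1$. By (B1) and Step 3, Lemma~\ref{lem:pump}
applies to each of these $\ell$ blocks. Apply it with $H=2K\nu\ell$,
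obtaining matrices $N'_1,\dots,N'_\ell$. Concatenate the new shifted
walks and repeat the result $\nu$ times. This gives a walk $y$ from
$\tau$ to $\tau$ and an integer $\beta$ with
\[
M_y-\beta=(N'_1\cdots N'_\ell)^\nu .
\]
The entries used by $\chi$ are smaller than $\theta$, so they are
preserved. Hence $\phi(y)-\beta\le-\nu$.

Now consider any sequence of $\nu\ell$ consecutive entries in this
product that leads from $R$ to $C$. All entries of the $N'_i$ exceed
$-2K$, by (B1) and Lemma~\ref{lem:pump}(i). There are two cases.
\begin{itemize}
\item Some entry $(p,q)$ of the sequence has $N_i(p,q)>L/4$. Then
$N'_i(p,q)\ge H$, and the sum of the sequence is nonnegative.
\item No entry does. Applying (a) forward and (b) backward shows that the
sequence lies in both sets $R$ and $C$ of every label it passes. So (c)
applies to each of its entries. Since $\theta\ge6K\ge u'(q)-u(p)$,
inequality (c) remains true with $N'_i$ in place of $N_i$. These
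inequalities telescope, and the sum is at least $-6K$.
\end{itemize}
It follows that $M_y(R,C)-\phi(y)\ge\nu-6K$. The sets $R$ and $C$ do not
depend on $\nu$, so this contradicts Lemma~\ref{lem:level}(ii). Hence
$(P_0)$ fails, as required. \qed

\section{Disambiguation algorithm}
\label{sec:algo}

The algorithm has two steps.
\begin{enumerate}
\item Construct $U_\theta$ for $\theta=2(2W)^{(cn^3)^n}+4W$.
\item Return $U_\theta$ if no string $x$ has $A(x)<U_\theta(x)$.
Otherwise, report that $A$ is not disambiguable.
\end{enumerate}
One may also try the thresholds $1,2,4,\dots$ first and stop at the first
success.

\begin{theorem}
\label{th:algo}
The algorithm returns an unambiguous WFA equivalent to $A$ if and only if
one exists. Its output has at most $(2W)^{2^{O(n\log n)}}$ states, and
weights of absolute value at most $W$. It can be run in exponential
working space.
\end{theorem}

\begin{proof}
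Correctness and the size bound follow from Propositions~\ref{prop:pruned}
and~\ref{prop:necessary} and Theorem~\ref{th:defect}. A state of
$U_\theta$ takes exponentially many bits, and its transitions can be
computed in that space.

For the second step, form the product of $A$ and $U_\theta$, with the
weights of $U_\theta$ negated, and let $V$ be its number of states. Since
$U_\theta$ is unambiguous, some $x$ has $A(x)<U_\theta(x)$ if and only if
the product has a negative accepting path. This happens if and only if it
has such a path with fewer than $V$ transitions, or an accessible and
coaccessible negative cycle with at most $V$ transitions. Either object
can be guessed one transition at a time, with counters of $O(\log(VW))$
bits. Savitch's theorem completes the proof. \qed
\end{proof}

By Proposition~\ref{prop:pruned}, the algorithm succeeds whenever
pre-disambiguation terminates, in particular under the weak twins
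property. Its domain is strictly larger. For example, take two states,
both initial and final, with $a$-loops of weights $0$ and $1$. This WFA
is constant on $a^*$, but $\Delta_\R=\infty$ for every admissible $\R$.

The next two theorems are proved in Appendices~\ref{app:seq}
and~\ref{app:term}.

\begin{theorem}
\label{th:seq}
Sequentializability is decidable in exponential space. A sequentializable
WFA has a deterministic equivalent with at most $(2W)^{2^{O(n\log n)}}$
states.
\end{theorem}

\begin{theorem}
\label{th:term}
Given $A$ and an admissible relation $\R$, one can decide in exponential
space whether $\R$-pre-disambiguation terminates. It does so if and only
if $\Delta_\R$ is below a bound of the form $(2W)^{2^{O(n\log n)}}$ that
depends only on $n$ and $W$.
\end{theorem}

\section{Lower bounds}
\label{sec:lower}

We use one elementary property of unambiguous automata.

\begin{lemma}
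\label{lem:ramp}
Let $U$ be an unambiguous WFA, $x$ a string, $\lt f$ a letter and
$g\in\mathbb N$. If $U(x\lt f^k)=U(x)+\min(k,g)<\infty$ for all $k\ge0$,
then $U$ has more than $g$ states.
\end{lemma}

\begin{proof}
Otherwise, the accepting path of $x\lt f^g$ has a cycle labeled with
$\lt f^i$, where $1\le i\le g$, within the suffix $\lt f^g$. Deleting
this cycle shows that its weight is $i$. Repeating it shows that its
weight is $0$. \qed
\end{proof}

\subsection{Repeated squaring}

In the automata below, all states are initial with weight $0$. We regard
each state $q$ as a \emph{register} holding $\alpha(x,q)$, and use the
same symbol for a register and its value. The registers carry a partial
order $\preceq$. A letter performs a simultaneous assignment, which
leaves unmentioned registers unchanged. It then \emph{settles} the
registers by replacing each $p$ with $\min_{q\succeq p}q$. The combined
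map is min-plus linear, so it defines the transition matrix of the
letter. All values stay finite, and after each letter they respect the
order.

Fix $m\ge1$ and $K_0\ge2$, and let $K_j=K_0^{2^j}$. We use registers
$r_0,\dots,r_{m+1}$ and $a_j,b_j,c_j$ for $1\le j\le m$, with the order
generated by
\[
r_{j+1}\prec c_j\prec r_j\prec a_j\prec r_{j-1},\qquad
r_j\prec b_j\prec r_{j-1}.
\]
The index of a register or a letter is called its \emph{rank}. Let
$\mathrm{drop}_j$ abbreviate the following assignments: every register
$\succeq r_{j-1}$ receives $r_{j-1}-1$ and, if $j\ge2$, the register
$c_{j-1}$ receives $r_j$. There is a letter $\lt{lift}_0$, which sets
$r_0\gets r_1+K_0$, and there are four letters for each $1\le j\le m$:
\[
\begin{array}{l@{\quad}l}
\lt{load}_j: & \mathrm{drop}_j,\quad a_j\gets r_{j-1}-1,\quad
 b_j\gets r_{j-1}-1,\quad c_j\gets r_{j+1};\\[2pt]
\lt{step}_j: & \mathrm{drop}_j,\quad a_j\gets a_j-1,\quad
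 c_j\gets c_j+1;\\[2pt]
\lt{carry}_j: & \mathrm{drop}_j,\quad a_j\gets r_{j-1}-1,\quad
 b_j\gets b_j-1,\quad c_j\gets c_j+1;\\[2pt]
\lt{lift}_j: & p\gets c_j+1\text{ for all }p\succeq r_j,\quad
 c_j\gets r_{j+1}.
\end{array}
\]

Write $g_j=r_j-r_{j+1}$. To increase this gap by one, the register $c_j$
must first climb from $r_{j+1}$ to $r_j$. The climb is timed by a
two-digit counter in base $K_{j-1}$, with digits $a_j-r_j$ and $b_j-r_j$.
If a digit is exhausted and is decremented again, settling lowers $r_j$
and cancels the gain. We use the invariant
\begin{equation}
\label{eq:inv}
\begin{aligned}
&g_j\le K_j &&(0\le j\le m),\\
&g_j=K_j\ \Longrightarrow\ \Phi_j<K_j &&(1\le j\le m),
\end{aligned}
\end{equation}
where $\Phi_j=(c_j-r_{j+1})+(a_j-r_j)+K_{j-1}(b_j-r_j)$.

We will add further registers, each lying either between $r_{m+1}$ and
$r_m$ or below $r_{m+1}$. The letters above affect them only through
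settling. The next lemma allows for such registers and is proved in
Appendix~\ref{app:gadget}.

\begin{lemma}
\label{lem:gadget}
\begin{enumerate}
\item[(i)] Each letter above preserves \eqref{eq:inv}. So does any letter
that performs $\mathrm{drop}_{m+1}$ and otherwise only adds $-1$, $0$ or
$1$ to added registers.
\item[(ii)] Let $0\le j\le m$. From any values that respect the order and
satisfy \eqref{eq:inv}, some string of letters of rank at most $j$ leads
to $g_j=K_j$, while changing only registers of rank at most $j$. In
particular, it leaves the added registers unchanged.
\end{enumerate}
\end{lemma}

\subsection{Size and hardness}

\begin{theorem}
\label{th:size}
For all $m\ge1$ and $W\ge2$, there is a WFA with $4m+3$ states and
weights in $\{-1,0,1,W\}$ on which weighted determinization terminates,
but every unambiguous equivalent of which has more than $W^{2^m}$ states.
\end{theorem}

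\begin{proof}
Take $K_0=W$. Add a register $o$ with $r_{m+1}\prec o\prec r_m$, and make
it the only final state, with weight $0$. Add a letter $\lt f$ that sets
$o\gets o+1$. This letter changes no other register, so \eqref{eq:inv}
always holds and $\Delta_{\R_0}\le\sum_jK_j$. By
Lemma~\ref{lem:gadget}(ii), some string $x$ leads to $o=r_{m+1}=0$ and
$r_m=K_m$. Then $A(x\lt f^k)=\min(k,K_m)$, and Lemma~\ref{lem:ramp}
applies. \qed
\end{proof}

\begin{theorem}
\label{th:complete}
The following properties of a WFA with integer weights are
\EXPSPACE-complete: being disambiguable, being sequentializable,
termination of $\R^*$-pre-disambiguation, and termination of weighted
determinization. Hardness holds already for weights in $\{0,1,2,3\}$.
\end{theorem}

\begin{proof}
The upper bounds are Theorems~\ref{th:algo}, \ref{th:seq}
and~\ref{th:term}. For hardness we reduce from coverability in vector
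addition systems, in the following form. Given
$\mathcal V\subseteq\{-1,0,1\}^d$ with $d\ge2$, call a vector
\emph{reachable} if it can be obtained from $(1,0,\dots,0)$ by adding
elements of $\mathcal V$ one at a time without leaving $\mathbb N^d$. The
question is whether some reachable vector has a positive last coordinate.
This problem is \EXPSPACE-hard \cite{Lipton}; control states are encoded
as coordinates in the usual way. A positive instance has a witnessing
sequence of length $2^{2^{O(d\log d)}}$ \cite{Rackoff}. We can thus take
$K_0=2$ and $m=O(d^2)$ so that all coordinates along that sequence are
smaller than $K_m$.

Add registers $z_1,\dots,z_d$ with $r_{m+1}\prec z_i\prec r_m$, and a
register $o\prec r_{m+1}$. The only final state is $o$, with weight $0$.
Add the following letters.
\begin{itemize}
\item For each $v\in\mathcal V$, a letter that performs
$\mathrm{drop}_{m+1}$ and $z_i\gets z_i+v_i$ for all $i$.
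\item A letter $\lt{restart}$. With $\mu=\min(r_{m+1}+1,z_d)$, it assigns
$\mu$ to $r_{m+1},c_m,z_2,\dots,z_d$, and it assigns $\mu+1$ to $z_1$ and
to all registers $\succeq r_m$.
\item A letter $\lt f$ that sets $o\gets o+1$.
\end{itemize}
The automaton is trim and is built in polynomial time. After
$\lt{restart}$, we have $g_m=1$ and $g_j=0$ for $j<m$. The letter $\lt f$
changes only $o$. Together with Lemma~\ref{lem:gadget}(i), this shows
that \eqref{eq:inv} always holds. Write $\gamma=r_{m+1}-o$ and
$\mathbf z=(z_i-r_{m+1})_{i\le d}$.

Suppose that the instance is positive. After $\lt{restart}$, read the
witnessing sequence, using Lemma~\ref{lem:gadget}(ii) to restore
$g_m=K_m$ before each of its letters. Settling then changes nothing, and
$\mathbf z$ follows the sequence. A further $\lt{restart}$ increases
$\gamma$ by one. Repeating this makes $\gamma$ arbitrarily large. If $x$
leads to a gap $\gamma$, then $A(x\lt f^k)=A(x)+\min(k,\gamma)$. By
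Lemma~\ref{lem:ramp}, $A$ is not disambiguable. By
Proposition~\ref{prop:pruned}, it then has none of the four properties.

Suppose that the instance is negative. We show by induction that
$\gamma\le1$, and that if $\gamma=1$ then $\mathbf z$ is bounded
coordinatewise by a reachable vector.
\begin{itemize}
\item The letter $\lt f$, and any letter that lowers $r_{m+1}$, leads to
$\gamma=0$.
\item The letter $\lt{restart}$ leads to $\mathbf z=(1,0,\dots,0)$ and
increases $\gamma$ by at most one. If $\gamma=1$ beforehand, then
$z_d=r_{m+1}$ by induction, so $\gamma$ does not increase.
\item In the remaining cases $r_{m+1}$ and $o$ are unchanged. A letter of
rank at most $m$ can only lower $\mathbf z$. A letter $v\in\mathcal V$
that does not lower $r_{m+1}$ satisfies $\mathbf z+v\ge0$, and leads to a
vector bounded by $\mathbf z+v$. If $\mathbf z\le\mathbf y$ with
$\mathbf y$ reachable, then $\mathbf y+v$ is reachable too.
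\end{itemize}
Hence $\Delta_{\R_0}\le1+\sum_jK_j$, and $A$ has all four properties.

The transition weights lie in $\{-1,0,1,2\}$. Adding $1$ to each of them
adds $|x|$ to $A(x)$ and affects none of the four properties. Finally,
\EXPSPACE\ is closed under complement. \qed
\end{proof}

\section{Conclusion}

Over the tropical semiring with integer weights, a WFA can be
disambiguated in exponential space whenever it has an unambiguous
equivalent. The associated decision problems are \EXPSPACE-complete, and
the worst-case size of the result is doubly exponential. Some questions
remain. Our size bounds $W^{2^{\Omega(n)}}$ and $(2W)^{2^{O(n\log n)}}$
differ by a factor $\log n$ in the top exponent. We have not closed this
gap; the analogous one for coverability was closed in \cite{KMSSW}. Our
arguments also use the discreteness of the weights, and they do not cover
arbitrary real weights or other semirings.

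\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:pump}}
\label{app:pump}

We need a bound for the limitedness problem that is linear in the size of
a deterministic constraint. The argument is Boja\'nczyk's
\cite{Bojanczyk}; we repeat it in order to count states. It uses two
standard theorems. A nondeterministic B\"uchi automaton with $k$ states
has an equivalent deterministic parity automaton with $(2k)^{O(k)}$
states \cite{Piterman}. The winner of a finite parity game has a
positional winning strategy \cite{EJ}.

\begin{lemma}
\label{lem:limited}
Let $B$ be a WFA with $d$ states, transition weights in $\{0,\dots,w\}$,
and initial and final weights $0$. Let $\mathcal L$ be accepted by a
complete deterministic automaton with $S$ states. If $B$ is bounded on
$\mathcal L$, then $B(x)\le wS(2d)^{O(d)}$ for all $x\in\mathcal L$.
\end{lemma}

\begin{proof}
Consider the following game, where $Y_0$ is the set of initial states of
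$B$. In round $i$, the first player picks a letter $a_i$. The second
player picks a set $T_i$ of $a_i$-transitions with origins in $Y_{i-1}$,
and $Y_i$ is the set of their destinations. The second player wins if
both of the following hold:
\begin{enumerate}
\item[(1)] $Y_i$ contains a final state whenever
$a_1\cdots a_i\in\mathcal L$;
\item[(2)] no infinite path through $T_1T_2\cdots$ has infinitely many
transitions of positive weight.
\end{enumerate}
Let $b$ bound $B$ on $\mathcal L$. The second player wins by picking the
transitions $(p,a_i,k,q)$ that satisfy
$\alpha(a_1\cdots a_{i-1},p)+k=\alpha(a_1\cdots a_i,q)\le b$, with
$\alpha$ computed in $B$. Indeed, $Y_i$ is then the set of states with
value at most $b$, and every path through the chosen sets weighs at most
$b$.

The negation of (2) is recognized by a B\"uchi automaton with $2d$
states. Take the product of a deterministic parity automaton for (2), the
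sets $Y_i$, and the automaton for $\mathcal L$, and let violations of (1)
lead to a losing sink. This is a parity game with $G\le S(2d)^{O(d)}$
positions for the first player. Fix a positional winning strategy for the
second player.

Play $x\in\mathcal L$ against this strategy. By (1), the chosen sets
contain an accepting path. If that path had more than $Gd$ positive
transitions, two of them would start in the same state of $B$ and the
same game position. The first player could then repeat the intervening
factor forever and violate (2). Hence $B(x)\le wGd$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:pump}]
Let $\Gamma$ be the finite set of pairs $(e,\beta)$ that occur in the
given shifted walk. The walk carries a path of shifted weight less than
$\theta$, and every prefix and suffix of this path weighs at least
$-\theta$. So each of its transitions weighs less than $3\theta$.
Therefore all finite entries of $M_e-\beta$, for $(e,\beta)\in\Gamma$,
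are less than $3\theta+2W\le4\theta$.

We define a deterministic automaton $\mathcal D$ over $\Gamma$. Its
states are triples $(\sigma,g,Z)$, where $\sigma$ is a context,
$g\in\{-\theta,\dots,0\}^{X_\sigma}$, and $Z$ is an
$X_\tau\times X_\sigma$ matrix over $\{0,\dots,2\theta\}$. In the initial
state, $\sigma=\tau$, $g=0$, and $Z$ has $0$ on the diagonal and
$2\theta$ elsewhere. On reading $(e,\beta)$, where $e$ goes from $\sigma$
to $\sigma'$, the automaton computes
\begin{align*}
g'(q)&=\min\bigl(0,\ \min_p\,(g(p)+M_e(p,q)-\beta)\bigr),\\
\kappa(p,q)&=g(p)+M_e(p,q)-\beta-g'(q),\\
Z'&=\min(Z\kappa,2\theta).
\end{align*}
It moves to $(\sigma',g',Z')$, provided that $g'\ge-\theta$. The finite
entries of the \emph{cost matrix} $\kappa$ lie in $[0,5\theta]$. The
value $g(q)$ is the least shifted weight of a segment ending in $q$ at
the current position. So $\mathcal D$ can read the given shifted walk.
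Let $(\tau',g,Z)$ be the state it reaches.

Consider any shifted walk, with matrix $N'$, that leads to this same
state. Along it the costs telescope, so the product of the cost matrices
has entries $N'(p,q)-g(q)$. Since costs are nonnegative, truncating at
each step gives $Z(p,q)=\min(N'(p,q)-g(q),2\theta)$. As $g\ge-\theta$, we
obtain
\[
\min(N'(p,q),\theta)=\min(Z(p,q)+g(q),\theta).
\]
The same identity holds for $N$. Thus every such walk satisfies (i).

Let $\mathcal L$ be the set of runs of $\mathcal D$ from its initial
state to $(\tau',g,Z)$, viewed as strings of transitions. It is accepted
by a complete deterministic automaton with at most
$1+4^n(\theta+1)^n(2\theta+1)^{n^2}$ states. Let
$Y=\{(p,q):N(p,q)>\theta^{c_1n^2}\}$. If $Y$ is empty, the given walk
will do.

Otherwise, define a WFA $B$ with state set $Q\times Q$. Its initial
states are the pairs $(p,p)$ with $p\in X_\tau$, and its set of final
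states is $Y$. On reading a transition of $\mathcal D$ with cost matrix
$\kappa$, it moves from $(p,q)$ to $(p,q')$ with weight $\kappa(q,q')$,
when this is finite. On the run of a shifted walk with matrix $N'$, the
value of $B$ is $\min_{(p,q)\in Y}(N'(p,q)-g(q))$. For the given walk,
this exceeds $\theta^{c_1n^2}$.

Since $\theta\ge\max(n,2)$, the bound of Lemma~\ref{lem:limited} for $B$
and $\mathcal L$ is at most $\theta^{c_1n^2}$ for a suitable absolute
constant $c_1$. So $B$ is unbounded on $\mathcal L$. A run on which its
value is at least $H+\theta$ gives a shifted walk that satisfies (ii).
\qed
\end{proof}

\section{Proof of Theorem~\ref{th:seq}}
\label{app:seq}

\begin{proof}
Let $\theta$ be the threshold of Section~\ref{sec:algo}, and put
$V=4^n(\theta+2)^n$ and $\theta'=\theta+2W(V^2+n)$. Let $D$ be the
deterministic WFA obtained by the pruned construction with threshold
$\theta'$ and without contexts. Its states are vectors indexed by $Q$,
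its initial state is $[\lambda]$, and it moves from $s$ to $[sM_a]$ with
weight $\min(sM_a)$ when this is finite. A state $s$ is final when
$\min_{q\in F}(s(q)+\rho(q))$ is finite, and that is its final weight.
This automaton has at most $(\theta'+2)^n=(2W)^{2^{O(n\log n)}}$ states.

As in Proposition~\ref{prop:pruned}, we have $D\ge A$. Moreover $D=A$ if
no prefix of an optimal path weighs more than $\theta'$ above another
path from $I$ with the same label. We verify this condition when $A$ is
sequentializable. In that case $\defect(A)$ is finite, and $U=U_\theta$
is equivalent to $A$.

Let $\pi$ be an optimal path for $xy$, and let $\pi_x$ be its accumulated
weight after $x$. Let $\chi$ be the weight of any path from $I$ labeled
with $x$. Since $A$ is trim, there is a string $y'$ with $|y'|<n$ and
$A(xy')\le\chi+nW$. Let $\mu$ and $\mu'$ be the weights accumulated after
$x$ by the accepting paths of $U$ for $xy$ and $xy'$. Then
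$\pi_x\le\mu+\theta$ by \eqref{eq:survive}, and
$\mu'\le A(xy')+nW\le\chi+2nW$.

These two prefixes form a path in $U\times U$. Suppose that some path
with the same endpoints contains a cycle whose two components have
different weights. Pumping that cycle gives strings $x_k$ for which
$A(x_ky)-A(x_ky')$ is finite and unbounded. This is impossible, because
in a deterministic WFA the difference depends only on the state reached
by $x_k$. So cycles can be deleted without changing $\mu-\mu'$, until
fewer than $V^2$ transitions remain. Hence $|\mu-\mu'|\le2WV^2$, and
$\pi_x\le\chi+\theta'$.

Thus $A$ is sequentializable if and only if $D=A$. To test this, we
search for a string accepted by $A$ and not by $D$, and then for a
negative accepting path in the product, as in Theorem~\ref{th:algo}. Both
searches take exponential space. \qed
\end{proof}

\section{Proof of Theorem~\ref{th:term}}
\label{app:term}

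\begin{proof}
Build a WFA $A^\#$ by adding two states $1$ and $2$ to $A$. They are the
only final states and have final weight $0$. Whenever $p\,\R\,q$ or
$q\,\R\,p$, add a new letter $\#_{pq}$ with transitions $p\to1$ and
$q\to2$ of weight $0$. Add a new letter $\lt f$ with transitions $1\to1$
of weight $1$, and $2\to2$ and $2\to1$ of weight $0$. Since $\R$ is
reflexive, $A^\#$ is trim. We have
\[
A^\#(x\,\#_{pq}\,\lt f^k)=\min(\alpha(x,p)+k,\ \alpha(x,q)).
\]

Suppose that $A^\#$ has an unambiguous equivalent with $V$ states.
Lemma~\ref{lem:ramp} gives $\alpha(x,q)-\alpha(x,p)<V$ whenever
$p,q\in\delta(I,x)$ are related in either order. Hence $\Delta_\R<V$.

Conversely, suppose that $\Delta_\R$ is finite. Two states of $A^\#$
reached by the same string are either both in $Q$ or both in $\{1,2\}$.
If two states of $Q$ accept a common string in $A^\#$, then some string
takes them to states related by $\R$ in one order or the other. By
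admissibility they are themselves related, so their values differ by at
most $\Delta_\R$. When the values of $1$ and $2$ are both finite, they
also differ by at most $\Delta_\R$. Thus the quantity $\Delta_{\R^*}$ of
$A^\#$ is finite, and $A^\#$ is disambiguable by
Proposition~\ref{prop:pruned}.

So $\Delta_\R$ is finite if and only if $A^\#$ is disambiguable. Both
claims now follow from Theorem~\ref{th:algo} applied to $A^\#$, which has
$n+2$ states. \qed
\end{proof}

\section{Proof of Lemma~\ref{lem:gadget}}
\label{app:gadget}

\begin{proof}
(i) Fix $j$, and use primes for the values after a letter, including its
settling. We treat the additional letters in the statement as letters of
rank $m+1$. For $j=0$, statements about $\Phi_j$ are to be ignored. There
are four cases.

\emph{Letters of rank less than $j$, and $\lt{load}_j$, $\lt{step}_j$,
$\lt{carry}_j$.} These assign only to registers $\succ r_j$, and possibly
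to $c_j$, which receives a value of at least $r_{j+1}$. Hence
$r'_j\le r_j$ and $r'_{j+1}=\min(r_{j+1},r'_j)$. If $r'_j<r_j$, then
$g'_j<K_j$ and we are done. Otherwise $r_j$ and $r_{j+1}$ are unchanged,
and we examine $\Phi_j$, which settling can then only lower.
\begin{itemize}
\item A letter of lower rank does not increase $\Phi_j$.
\item Nor does $\lt{step}_j$, which adds $1$ to $c_j$ and subtracts $1$
from $a_j$.
\item The letter $\lt{carry}_j$ adds $1$ to $c_j$, adds at most
$g_{j-1}-1\le K_{j-1}-1$ to $a_j$, and subtracts $1$ from $b_j$. So it
does not increase $\Phi_j$ either.
\item The letter $\lt{load}_j$ gives
$\Phi'_j\le(K_{j-1}-1)(1+K_{j-1})=K_j-1$.
\end{itemize}

\emph{The letter $\lt{lift}_j$.} For $j=0$ it gives $g'_0=K_0$. For
$j\ge1$, the invariant implies $c_j-r_{j+1}<K_j$, because this difference
is at most both $g_j$ and $\Phi_j$. The register $r_{j+1}$ is unchanged,
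so $g'_j=c_j+1-r_{j+1}\le K_j$. Also $\Phi'_j=0$.

\emph{Letters that perform $\mathrm{drop}_{j+1}$.} Every register
$\succeq r_{j+1}$ retains or receives a value of at least $r_{j+1}-1$.
Hence $r'_{j+1}\ge r_{j+1}-1$. Since $r'_j=r_j-1$, we get $g'_j\le g_j$.
Moreover $a'_j=b'_j=r'_j$ and $c'_j\le r_{j+1}$, so $\Phi'_j\le1<K_j$.

\emph{All remaining letters.} These assign a common value to all
registers $\succeq r_{j+1}$, so $g'_j=0$.

\smallskip
(ii) We use induction on $j$. For $j=0$, read $\lt{lift}_0$. Let $j\ge1$
and suppose that $g=g_j<K_j$. It suffices to increase $g_j$ by one.

Read $\lt{load}_j$, and then $g$ further letters, each of which is
$\lt{step}_j$ if $a_j>r_j$ and $\lt{carry}_j$ otherwise. Before each of
these $g+1$ letters, use the induction hypothesis to restore
$g_{j-1}=K_{j-1}$. The number $(a_j-r_j)+K_{j-1}(b_j-r_j)$ starts at
$K_j-1\ge g$ and decreases by one at each of the $g$ letters. Its two
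digits stay in $\{0,\dots,K_{j-1}-1\}$. Meanwhile, $c_j$ rises from
$r_{j+1}$ to $r_{j+1}+g=r_j$. All the assignments made by these $g+1$
letters respect the order, so settling changes nothing.

Finally, read $\lt{lift}_j$. This increases $r_j$ by one and changes only
registers of rank at most $j$. \qed
\end{proof}

\end{document}
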